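\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\J}{\mathsf J}
\newcommand{\Rho}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{On the range of Branson's $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge5$ and $4\le 2N\le n$. We prove that every smooth function on
a closed manifold of dimension $n$ is the $Q$-curvature of order $2N$
of some Riemannian metric. In particular, every such manifold carries
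a metric of constant positive $Q$-curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and formulation of the main result}

Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$, and let
$2\le2N\le n$. Graham, Jenne, Mason and Sparling \cite{GJMS}
constructed a natural differential operator $P_{2N}(g)$ with leading
part $\Delta_g^N$ (our Laplacian is non-positive) such that
\[
e^{(\frac n2+N)\omega}P_{2N}(e^{2\omega}g)(u)
=P_{2N}(g)(e^{(\frac n2-N)\omega}u),\qquad \omega\in C^\infty(M).
\]
It is formally self-adjoint \cite{GZ}. Branson's $Q$-curvature
\cite{B} is defined by
\[
P_{2N}(g)(1)=(-1)^N\left(\frac n2-N\right)Q_{2N}(g)
\]
in the \emph{subcritical} case $2N<n$, and by continuation in the
dimension in the \emph{critical} case $2N=n$. With the Schouten tensor
$\Rho$ and its trace $\J=\scal/(2n-2)$, the sequence begins with
\[
Q_2=\J,\qquad Q_4=\frac n2\J^2-2|\Rho|^2-\Delta\J .
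\]

The algebraic structure of these quantities is known. Juhl \cite{J1}
proved a recursion which determines $Q_{2N}$ from lower-order data and
the holographic coefficients of a Poincar\'e--Einstein metric. Closed
formulas followed in \cite{J2} and \cite{FG2}. Here we ask what
$Q_{2N}$ says about the underlying manifold: \emph{which functions on
a closed manifold are $Q$-curvatures?}

For $Q_2$, the answer depends on the topology. By the work of K\hspace{0pt}azdan
and Warner \cite{KW}, all functions occur exactly when $M$ admits
positive scalar curvature, and this fails for instance for tori
\cite{GrL}. For $Q_4$ in dimension four, the formula
\[
8\pi^2\chi(M)=\int_M\Big(\frac14|W|^2+Q_4\Big)\,dvol
\]
excludes positive functions whenever $\chi(M)\le0$. Our main result
says that these are the only two cases in which the topology matters.

\begin{thm}\label{main}
Let $M$ be a closed manifold of dimension $n\ge5$, and let
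$4\le2N\le n$. For every $f\in C^\infty(M)$ there is a smooth
Riemannian metric $g$ on $M$ with
\[
Q_{2N}(g)=f .
\]
\end{thm}

In particular, each of the constants $1$, $0$ and $-1$ is realized on
every such manifold. Theorem \ref{main} is a consequence of the
following two results.

\begin{thm}\label{pos}
If $n\ge5$ and $4\le2N\le n$, every closed $n$-manifold admits a
metric with $Q_{2N}>0$.
\end{thm}

\begin{thm}\label{lower}
Let $(M,g)$ be closed of dimension $n\ge3$, let $2\le2N\le n$, and let
$f<Q_{2N}(g)$ be a smooth function. Then $g$ is a limit in $C^{N-1}$
of smooth metrics $g'$ with $Q_{2N}(g')=f$.
\end{thm}

Indeed, $Q_{2N}(t^2g)=t^{-2N}Q_{2N}(g)$. Hence a small multiple of the
metric in Theorem \ref{pos} satisfies the hypothesis of Theorem
\ref{lower}.

Let us compare with earlier work. Constant $Q$-curvature has mostly
been sought within a given conformal class. In the critical case, this
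was done in \cite{CY}, \cite{DM} and \cite{Nd}; here the sign of the
constant is that of the conformal invariant $\int Q_n$. The subcritical
results \cite{GM}, \cite{HY}, \cite{MV}, \cite{MN} assume positivity of
curvatures or of Green's functions. They leave open which manifolds
satisfy such assumptions.

The closest predecessor is the work of Lin and Yuan \cite{LY}, whose
local results were extended to other invariants in \cite{CLY}. They
proved that all functions are fourth-order $Q$-curvatures \emph{if} $M$
has a metric with $Q_4=0$ which is not $Q$-singular. They also proved
that a metric on $T^n$ with $Q_4\ge0$ is flat if it is close to a flat
metric, if it is locally conformally flat, or if $n=4$. Theorem
\ref{main} shows that the first conclusion needs no hypothesis for
$n\ge5$, and that the rigidity of tori has no global version in these
dimensions. For $N=1$, Theorem \ref{lower} is a variant of a theorem of
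Lohkamp \cite{Lo2}. We make no claim about the positivity of the
operators $(-1)^NP_{2N}$ of our metrics, or about the orders $2N>n$
which exist in odd dimensions.

The main point is Theorem \ref{pos}. Consider the distance $\rho$ to a
linear subspace of codimension $2N-2$ in $\R^n$. Then
$(-\Delta)^N\rho^s>0$ for all $s\in[-1,3]$, except for double zeros at
$s=0$ and $s=2$. A calculation of holographic coefficients shows that
a small anisotropic deformation of the metric removes both zeros. In
the subcritical case, this allows us to join the pole $\rho^{-1}$ to a
smooth function through strict supersolutions. We then insert this
model along a fine net of tori. The critical case needs a different
model, which comes from hyperbolic $3$-manifolds fibering over the
circle.

Three general devices are borrowed. Deformations along a fine net go
back to Lohkamp \cite{Lo1} and, for linear equations, to Cioranescu and
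Murat \cite{CM}. Slowly varying necks are familiar from surgery for
positive scalar curvature. Theorem \ref{lower} uses corrugations in the
spirit of Nash \cite{Na}.

Section \ref{quad} contains the calculation near the flat metric, and
Section \ref{model} the model. Theorem \ref{pos} is proved in Sections
\ref{sub} and \ref{crit}, and Theorem \ref{lower} in Section
\ref{low}. Throughout, we fix $N$ and write
\[
\PP=(-1)^NP_{2N},\qquad Q=Q_{2N},\qquad \lambda=\frac n2-N .
\]
Then $\PP(1)=\lambda Q$, and the transformation laws read
\begin{align}
\lambda\,u^{1+2N/\lambda}\,Q(u^{2/\lambda}g)&=\PP(g)u
&&\text{if }\lambda>0,\ u>0,\label{law1}\\
e^{n\omega}Q(e^{2\omega}g)&=Q(g)+\PP(g)\omega
&&\text{if }\lambda=0.\label{law2}
\end{align}
In coordinates, $Q(g)$ and $\PP(g)u$ are finite sums of monomials
\begin{equation}\label{mono}
A(g)\,\partial^{\alpha_1}g\cdots\partial^{\alpha_k}g
\quad\text{and}\quad
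A(g)\,\partial^{\alpha_1}g\cdots\partial^{\alpha_k}g\,\partial^\beta u,
\end{equation}
respectively. Each monomial contains $2N$ derivatives in total, and $A$
is a smooth function of the components of $g$.

\section{Holographic coefficients near the flat metric}\label{quad}

This section computes the quadratic part of $Q$ for the metrics
\[
g_\varphi=|dx|^2+e^{2\varphi(x)}dy_1^2+e^{-2\varphi(x)}dy_2^2,
\]
where $x$ varies in an open subset of $\R^{n-2}$. With the Euclidean
Laplacian $\Delta$, we put
\[
\varphi_0=\varphi,\qquad
\varphi_a=\frac{\Delta\varphi_{a-1}}{2a(n-2a)}\quad(1\le a\le N-1)
\]
and
\[
\ell_1=\frac{|d\varphi|^2}{2(n-1)},\qquad
\ell_j=-\frac{2}{j(j-1)}\sum_{a=1}^{j-1}a(j-a)\,\varphi_a\varphi_{j-a}
\quad(2\le j\le N).
\]

\begin{thm}\label{second}
Let $n\ge3$ and $2\le2N\le n$. Then
$Q(g_{\eps\varphi})=\eps^2B(\varphi)+O(\eps^3)$, where
\begin{equation}\label{Bform}
B(\varphi)=(-1)^N(N-1)!\sum_{j=1}^N\frac{2^{2j-1}j!}{(N-j)!}\,
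\Delta^{N-j}\ell_j .
\end{equation}
\end{thm}

The numerical coefficients in \eqref{Bform} are those of the part of
Juhl's formulas \cite{J1}, \cite{J2} which is linear in the holographic
coefficients. We derive them directly.

\begin{proof}
For a fixed $\varphi$ and an increasing number of flat directions, both
sides are rational in $n$ and regular at $n=2N$. Thus we may assume
$n>2N$.

Let $g_+=r^{-2}(dr^2+g_r)$ be the formal Poincar\'e--Einstein metric of
$g_{\eps\varphi}$ \cite{FG}. The series $g_r$ is even in $r$ and is
uniquely determined up to and including the order $r^{2N}$; we ignore
higher terms. The holographic coefficients $v_{2j}$ are defined by
\[
v(r)=vol(g_r)/vol(g_0)=1+v_2r^2+v_4r^4+\cdots .
\]
On trace-free and divergence-free tensors $k_r$, the Einstein equation
linearized at the flat metric is $k''+(1-n)k'/r+\Delta k=0$, where the
prime denotes $\partial_r$. Therefore the term of order $\eps$ in $g_r$
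is
\[
2\eps\,\Phi\,(dy_1^2-dy_2^2),\qquad \Phi=\sum_a\varphi_ar^{2a}.
\]
For $\ell=\log v$, the $dr^2$-component of the Einstein equation says
\[
\ell''-\frac{\ell'}r=-\frac14\tr\big((g_r^{-1}g_r')^2\big)
=-2\eps^2(\Phi')^2+O(\eps^3).
\]
Moreover, $v_2=-\J/2$ and $\scal(g_{\eps\varphi})=-2\eps^2|d\varphi|^2$.
Comparing coefficients gives
$\ell=\eps^2\sum_j\ell_jr^{2j}+O(\eps^3)$.

Next,
\begin{multline*}
r^{-\lambda-2}\big(\Delta_{g_+}+\lambda(n-\lambda)\big)(r^\lambda U)\\
=U''+\frac{1-2N}rU'+\ell'\Big(U'+\frac\lambda rU\Big)+\Delta_{g_r}U .
\end{multline*}
Given $U_0$, there is a unique $U=\sum_{j<N}U_jr^{2j}$ for which this
expression is $O(r^{2N-2})$. The coefficient of $r^{2N-2}$ is then
$P_{2N}(U_0)/(4^{N-1}(N-1)!^2)$; see \cite{GZ}. For $U_0=1$, all other
$U_j$ are $O(\eps^2)$. Modulo $O(\eps^3)$, we find
\begin{align*}
4j(N-j)U_j&=\Delta U_{j-1}+2j\lambda\eps^2\ell_j\qquad(1\le j<N),\\
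P_{2N}(1)&=4^{N-1}(N-1)!^2\,(\Delta U_{N-1}+2N\lambda\eps^2\ell_N).
\end{align*}
Now use $\prod_{i=j}^{N-1}4i(N-i)=4^{N-j}(N-j)!\,(N-1)!/(j-1)!$ and
divide by $(-1)^N\lambda$.
\end{proof}

The quadratic form $B$ has opposite signs on plane waves and on
logarithms. Both signs will be used.

\begin{cor}\label{signs}
\textup{(i)} There is a constant $\kappa>0$ such that, for all
$\xi\ne0$, the mean value of $B(\sin\langle\xi,x\rangle)$ is
$-\kappa|\xi|^{2N}$.

\textup{(ii)} Let $N\ge2$, and let $\rho$ be the Euclidean norm of the
first $2N-2$ components of $x$. Then $B(\log\rho)=q\rho^{-2N}$ with
$q>0$.
\end{cor}

\begin{proof}
(i) Only $j=N$ contributes to the mean value of \eqref{Bform}. Since
$2a<n$, each $\varphi_a$ is a positive multiple of $(-1)^a\varphi$.
Hence $(-1)^N\ell_N$ has negative mean value. This holds also for
$N=1$.

(ii) If $N=2$, then $\log\rho$ is harmonic and
$B=2\Delta\ell_1=\frac4{n-1}\rho^{-4}$. Let $N\ge3$. We have
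\begin{equation}\label{lap}
\Delta\log\rho=(2N-4)\rho^{-2},\qquad
\Delta\rho^{-2a}=-4a(N-2-a)\rho^{-2a-2}.
\end{equation}
It follows that $a\varphi_a=(-1)^{a-1}\gamma_a\rho^{-2a}$ with
\[
\gamma_1=\frac{N-2}{n-2},\qquad
\gamma_{a+1}=\frac{2(N-2-a)}{n-2-2a}\,\gamma_a .
\]
Thus $\gamma_1>\dots>\gamma_{N-2}>\gamma_{N-1}=0$. Every $\ell_j$ is a
multiple of $\rho^{-2j}$. By \eqref{lap}, $\Delta^{N-j}\ell_j=0$ for
$j\le N-2$. With $S_j=\sum_{a=1}^{j-1}\gamma_a\gamma_{j-a}$, the two
remaining terms of \eqref{Bform} give
\[
q=4^N(N-1)!^2\left(\frac{S_{N-1}}{N-2}-\frac{S_N}{N-1}\right).
\]
Finally, $S_{N-1}>0$ and
\[
S_N=\sum_{a=2}^{N-1}\gamma_a\gamma_{N-a}
\le\sum_{a=2}^{N-1}\gamma_{a-1}\gamma_{N-a}=S_{N-1}.\qedhere
\]
\end{proof}

\section{A model with positive $Q$-curvature}\label{model}

In this section and the next, we assume $4\le2N<n$ and set $m=2N-2$.
We write $\R^n=\R^m\times\R^{n-m}$ with coordinates $(x,y)$ and put
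$\rho=|x|$. A function of $\rho$ alone is called radial. For radial
$\varphi$, the metric $g_\varphi$ now takes the form
\[
g_\varphi=|dx|^2+e^{2\varphi}dy_1^2+e^{-2\varphi}dy_2^2
+dy_3^2+\dots+dy_{n-m}^2 .
\]

\begin{thm}\label{neck}
There are smooth radial functions $\varphi_*$ and $u_*>0$ on $\R^n$
such that $\varphi_*=0$ and $u_*=\rho^{-1}$ for $\rho\ge1$, and
\[
\PP(g_{\varphi_*})u_*>0\quad\text{on }\R^n .
\]
\end{thm}

We first study the action on powers of $\rho$. Let $t=\log\rho$. The
operator $\PP(g_\varphi)$ preserves radial functions. Rescaling $y_1$
and $y_2$ shows that its action on them does not change when a constant
is added to $\varphi$. Together with \eqref{mono} and the behaviour
under dilations, this gives
\begin{equation}\label{radial}
\rho^{2N}\PP(g_\varphi)u
=\sum_{k=0}^{2N}A_k(\partial_t\varphi,\dots,\partial_t^{2N}\varphi)\,
\partial_t^ku
\end{equation}
for radial $u$, with polynomials $A_k$. In particular, there is a
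polynomial $p(a,s)$ such that
\[
\PP(g_{a\log\rho})\rho^s=p(a,s)\rho^{s-2N}.
\]
From $\Delta\rho^s=s(s+2N-4)\rho^{s-2}$ we obtain
\begin{equation}\label{p0}
p(0,s)=s^2(s-2)^2\prod_{j=1}^{N-2}(2j+s)(2j+2-s).
\end{equation}

\begin{lemm}\label{window}
If $a\ne0$ is sufficiently small, then $p(a,s)>0$ for all
$s\in[-1,3]$.
\end{lemm}

\begin{proof}
Interchanging $y_1$ and $y_2$ shows that $p$ is even in $a$. So
$p(a,s)=p(0,s)+a^2p_1(a,s)$ with a polynomial $p_1$. Corollary
\ref{signs}(ii) and $\PP(1)=\lambda Q$ give $p_1(0,0)=\lambda q>0$.

The volume form of $g_\varphi$ is Euclidean, and
$\rho^{m-1-2N}d\rho=e^{-2t}dt$. Since $\PP$ is formally self-adjoint
(let $y$ vary in a torus), the operator $p(a,\partial_t)$ is formally
self-adjoint with respect to $e^{-2t}dt$. This means
$p(a,s)=p(a,2-s)$. Hence also $p_1(0,2)>0$. By \eqref{p0}, $p(0,s)$ is
positive on $[-1,3]\setminus\{0,2\}$, and the assertion follows.
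\end{proof}

\begin{proof}[Proof of Theorem \ref{neck}]
For small $a_0>0$, the polynomial $p$ is positive on the polygon with
consecutive vertices
\[
(0,3),\quad(a_0,3),\quad(a_0,-1),\quad(0,-1).
\]
Parametrize it by a smooth map $\tau\mapsto(a(\tau),s(\tau))$ which
equals $(0,3)$ for $\tau\le0$ and $(0,-1)$ for $\tau\ge1$. Define
$\varphi$ and $u>0$ by
\[
\partial_t\varphi=a(\eps t),\qquad \partial_t\log u=s(\eps t),
\]
with $\varphi=0$ for large $t$. By \eqref{radial},
\[
u^{-1}\rho^{2N}\PP(g_\varphi)u=p(a(\eps t),s(\eps t))+O(\eps)
\]
uniformly in $t$. We fix $\eps$ so small that this is positive.

For $\rho\le1$, the function $\varphi$ is constant, and we may assume
$u=\rho^3$. Here $\PP(g_\varphi)$ acts on functions of $x$ as
$(-\Delta)^N$. The identity
\[
(-\Delta)^N\rho^3=p(0,3)\rho^{1-m}
\]
holds in the sense of distributions on $\R^m$. In fact, the difference
of the two sides is supported at $0$ and homogeneous of degree
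$1-m>-m$. Convolution of $\rho^3$ with non-negative radial mollifiers
therefore gives smooth positive radial functions $u_j$ with
$(-\Delta)^Nu_j>0$. They converge to $\rho^3$ in $C^\infty$ on the
annulus $1/2\le\rho\le1$. For large $j$, a cut-off in this annulus
joins $u_j$ to $u$ and preserves the strict inequality. A dilation and
multiplication of $u$ by a constant give the stated normalization.
\end{proof}

\section{The subcritical case}\label{sub}

Let $(M,g)$ be an arbitrary closed Riemannian $n$-manifold. We first
construct a supersolution on the complement of a union of tori.

\begin{lemm}\label{net}
There are a finite disjoint union $K\subset M$ of embedded tori of
codimension $m$ with trivial normal bundles, and a function
$u_0\in C^\infty(M\setminus K)$, such that
\[
u_0\ge\tfrac12,\qquad \PP(g)u_0\ge\tfrac12,\qquad
|\nabla^ju_0|\le C_j\dist(\cdot,K)^{-j}\quad(j\ge0).
\]
\end{lemm}

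\begin{proof}
Choose $\Lambda\in\R$ so that $\PP(g)+\Lambda$ is invertible. The
inverse $G$ is a pseudodifferential operator of order $-2N>-n$. Hence
its kernel satisfies
\begin{equation}\label{green}
|\nabla_z^jG(z,z')|\le C_j\dist(z,z')^{2N-n-j}.
\end{equation}
Put $F=1-\PP(g)(1)$. Fix a torus $T$ of dimension $n-m$ with trivial
normal bundle in the open unit ball of $\R^n$. For small $\eps$, choose
a maximal $3\eps$-separated set $\{z_i\}\subset M$, with Voronoi cells
$M_i$. Let $K_i$ be the copy of $\eps T$ in normal coordinates at
$z_i$, and let $\sigma_i$ be its normalized volume measure. The $K_i$
are disjoint. Set
\[
K=\bigcup_iK_i,\qquad
\mu_\eps=\sum_i\Big(\int_{M_i}F\,dvol\Big)\sigma_i .
\]
Then $\mu_\eps\to F\,dvol$ weakly. The $|\mu_\eps|$-measure of a ball
of radius $R$ is at most $C\eps^mR^{n-m}$ for $R\le\eps$, and at most
$CR^n$ for $R\ge\eps$. Since $2N-m=2$, summation over dyadic annuli
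gives
\begin{equation}\label{tail}
\int_{\dist(z,z')\le R}\dist(z,z')^{2N-n}\,d|\mu_\eps|(z')\le CR^2
\end{equation}
uniformly in $z$ and $\eps$. Away from the diagonal, the kernel of $G$
is uniformly continuous. Therefore $w=GF-G\mu_\eps$ tends to $0$
uniformly as $\eps\to0$. On $M\setminus K$ we have
\[
\PP(g)(1+w)=1-\Lambda w .
\]
Thus $u_0=1+w$ satisfies the first two inequalities for small $\eps$.
The derivative bounds follow from \eqref{green} and \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos} for $2N<n$]
Identify a tubular neighbourhood of $K$ with a neighbourhood of
$\{0\}\times K$ in $\R^m\times K$, using the normal exponential map and
an orthonormal normal frame. Then $\rho=|x|$ is the distance to $K$.
Choose an orthonormal coframe $\theta_1,\dots,\theta_{n-m}$ on $K$.
Along $K$, we have $g=|dx|^2+\sum\theta_i^2$. Consequently,
\[
\PP(g)\rho^{-1}=p(0,-1)\rho^{-2N-1}+O(\rho^{-2N}),\qquad p(0,-1)>0 .
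\]
Let $\chi\ge0$ be a cut-off function in the tubular neighbourhood which
equals $1$ near $K$. Then $\PP(g)(\chi\rho^{-1})$ is bounded from below
on $M\setminus K$. We fix $\eta>0$ so that
$\eta\PP(g)(\chi\rho^{-1})\ge-1/4$.

Next, let $0\le\zeta\le1$ vanish for $\rho\le\rho_1$ and equal $1$
outside $\{\rho\le2\rho_1\}$, with $|\nabla^j\zeta|\le C_j\rho_1^{-j}$.
On $\rho_1\le\rho\le2\rho_1$, we have
$\PP(g)(\zeta u_0)=O(\rho_1^{-2N})$. For small $\rho_1$, this is
dominated by $\eta\PP(g)\rho^{-1}$. Hence
\[
u=\zeta u_0+\eta\chi\rho^{-1}
\]
satisfies $u>0$ and $\PP(g)u>0$ on $M\setminus K$, and
$u=\eta\rho^{-1}$ near $K$.

For small $\delta$, we modify $g$ and $u$ in $\{\rho\le\delta\}$ by
setting
\begin{align*}
g_\delta&=g+\big(e^{2\varphi_*(x/\delta)}-1\big)\theta_1^2
+\big(e^{-2\varphi_*(x/\delta)}-1\big)\theta_2^2,\\
u_\delta&=\eta\,\delta^{-1}u_*(x/\delta).
\end{align*}
By Theorem \ref{neck}, this defines a smooth metric and a smooth
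positive function on $M$. At a point of $K$, choose coordinates $y$ on
$K$ with $\theta_i=dy_i$ at that point, and dilate $(x,y)$ by
$\delta^{-1}$. Then $\delta^{-2}g_\delta$ converges to $g_{\varphi_*}$
in $C^\infty$ on compact sets, uniformly in the base point. It follows
that
\[
\eta^{-1}\delta^{2N+1}\PP(g_\delta)u_\delta
=\big(\PP(g_{\varphi_*})u_*\big)(x/\delta)+o(1)
\]
uniformly on $\{\rho\le\delta\}$. So $\PP(g_\delta)u_\delta>0$ on $M$
for small $\delta$. By \eqref{law1}, the metric
$u_\delta^{2/\lambda}g_\delta$ has positive $Q$-curvature.
\end{proof}

\section{The critical case}\label{crit}

Now let $n=2N\ge6$. Then $\lambda=0$, and the proof of Lemma
\ref{window} breaks down. In its place, we use metrics with large total
$Q$-curvature. In this section, $\rho=|x|$ for $x\in\R^n$. We define
$c_n>0$ by $(-\Delta)^N\log\rho=-c_n\delta_0$, and we note that
\begin{equation}\label{half}
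(-\Delta)^N(-\rho^{\pm1/2})=c\,\rho^{\pm1/2-n},\qquad
c=\frac14\prod_{j=1}^{N-1}\Big(4j^2-\frac14\Big)>0 .
\end{equation}

\begin{thm}\label{bubble}
For every $\beta>0$ there are a metric $g_*$ and a smooth function
$\omega_*$ on $\R^n$ such that
\[
Q(g_*)+\PP(g_*)\omega_*>0\quad\text{on }\R^n,
\]
and such that, outside a compact set, $g_*$ is Euclidean and
$\omega_*=\beta\log\rho-\rho^{-1/2}$.
\end{thm}

The proof needs two lemmas.

\begin{lemm}\label{fibre}
There is a closed Riemannian $n$-manifold $X$ with $\int_XQ\,dvol>0$
which fibers over the circle, with a fiber $Y$ such that $Y\times\R$
embeds in $\R^n$.
\end{lemm}

\begin{proof}
By \cite{GZ}, $\int Q\,dvol$ is a positive multiple of
$(-1)^N\int v_n\,dvol$.

For $n=6$, take $X=\Sp^2\times T^4$ with the unit sphere and a flat
torus, and $Y=\Sp^2\times T^3$. In this dimension,
\[
-48v_6=6\tr(\wedge^3\Rho)+(\mathcal B,\Rho),
\]
where $\mathcal B$ is the Bach tensor \cite{GJ}, \cite{J1}. The
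Schouten tensor of $X$ is parallel, and its eigenvalues $\Rho_i$ are
$(4,4,-1,-1,-1,-1)/20$. If $K_{ij}$ are the corresponding sectional
curvatures, then
\[
(\mathcal B,\Rho)=\sum_{i\ne j}(K_{ij}-\Rho_i-\Rho_j)\Rho_i\Rho_j
=\frac{600}{20^3},\qquad 6\tr(\wedge^3\Rho)=-\frac{120}{20^3}.
\]
Thus $v_6=-1/800$, which has the required sign.

Let $n\ge8$. There is a closed orientable hyperbolic $3$-manifold $Z$
which fibers over the circle \cite{Jo}. Its fiber $\Sigma$ is a
hyperbolic surface. We scale the factors of $E=Z\times Z\times\Sigma$
so that $\Ric(g_E)=-7g_E$, and take $X=\Sp^{n-8}\times E$. The sphere
is omitted if $n=8$. The metric
\[
g_+=dt^2+\sinh^2t\;g_{\Sp}+\cosh^2t\;g_E,\qquad r=2e^{-t},
\]
is a Poincar\'e--Einstein metric for $X$ (see \cite{GL}). Hence $v_n$
is the constant term of $\sinh^{n-8}t\,\cosh^8t$ as a Laurent
polynomial in $e^t$. In other words,
\[
v_n=\frac1{2\pi}\int_0^{2\pi}(i\sin\theta)^{n-8}\cos^8\theta\,d\theta,
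\]
and this has the sign $(-1)^N$.

The fiber is $Y=\Sp^{n-8}\times Z\times\Sigma\times\Sigma$. Since
$\Sigma\times\R$ embeds in $\R^3$, the product
$\Sigma\times\Sigma\times\R$ embeds in $\R^5$. Since $Z$ is
parallelizable, it embeds in $\R^8$ with trivial normal bundle, so
$Z\times\R^5$ embeds in $\R^8$. Finally, $\Sp^{n-8}\times\R^8$ embeds
in $\R^n$.
\end{proof}

A metric on $\R^n$ which is Euclidean outside a compact set defines a
smooth conformal structure on $\Sp^n=\R^n\cup\{\infty\}$. We call the
metric \emph{regular} if the kernel of $\PP$ for this conformal
structure consists of the constants.

\begin{lemm}\label{large}
There are regular metrics on $\R^n$ with arbitrarily large
$\int_{\R^n}Q\,dvol$.
\end{lemm}

\begin{proof}
Let $X_k$ be the union of $k$ consecutive fundamental domains in the
infinite cyclic cover of $X$, bounded by two fibers. Up to isometry,
collars of these fibers are independent of $k$. Double $X_k$ along its
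second boundary component, and smooth the metric near the seam in a way
independent of $k$. The double is diffeomorphic to $Y\times[-1,1]$, by
a map which restricts to the same fixed collar parametrization at both
ends. We insert it into $Y\times\R\subset\R^n$ and join it to the
Euclidean metric by a fixed interpolation. The resulting metric $h$ has
total $Q$-curvature $2k\int_XQ\,dvol+C$, with $C$ independent of $k$.

Now consider $h_\tau=(1-\tau)|dx|^2+\tau h$ for $0\le\tau\le1$, and
$\hat h_\tau=4(1+\rho^2)^{-2}h_\tau$ on $\Sp^n$. The maps
\[
H^n(\Sp^n)\to L^2(\Sp^n),\qquad
\omega\mapsto\PP(\hat h_\tau)\omega+\int_{\Sp^n}\omega\,dvol(\hat h_0),
\]
form an analytic family of Fredholm operators. It is invertible at
$\tau=0$, since on the round sphere
$\PP=\prod_{j=0}^{N-1}(-\Delta+j(n-1-j))$ \cite{B}. Hence it is
invertible for all but finitely many $\tau$, and for these $\tau$ the
metric $h_\tau$ is regular. We take $\tau$ close to $1$.
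\end{proof}

\begin{proof}[Proof of Theorem \ref{bubble}]
Choose a regular metric $g_*$ with $\int Q\,dvol>c_n\beta$. Let
$\omega_1$ be a smooth function which is supported in the Euclidean
region and equals $\beta\log\rho-\rho^{-1/2}$ for large $\rho$. By
\eqref{half}, $F_1=Q+\PP\omega_1$ equals $c\rho^{-n-1/2}$ for large
$\rho$. The divergence theorem gives
\[
\int F_1\,dvol=\int Q\,dvol-c_n\beta>0 .
\]
Hence there is a smooth $F>0$ which has the same integral as $F_1$ and
coincides with it outside a compact set. By regularity and the
conformal invariance of $(\PP\omega)\,dvol$, the equation
$\PP\omega_2=F-F_1$ has a solution which is smooth on $\Sp^n$ and
vanishes at $\infty$. Thus
$\partial^\alpha\omega_2=O(\rho^{-1-|\alpha|})$. Cutting off $\omega_2$
in $R\le\rho\le2R$ changes $Q+\PP(\omega_1+\omega_2)=F$ by
$O(\rho^{-n-1})$ in $\{\rho\ge R\}$. For large $R$, this preserves
positivity.
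\end{proof}

\begin{proof}[Proof of Theorem \ref{pos} for $2N=n$]
Let $g$ be any metric on $M$. The space $\KK=\ker\PP(g)$ has finite
dimension and contains the constants. Fix $\Lambda>\max(0,\max Q)$. The
evaluations at points of $M$ form a compact subset of $\KK^*$, and the
functional $\psi\mapsto\int(\Lambda-Q)\psi\,dvol$ is a positive
multiple of a point of its convex hull. So there are finitely many
distinct points $z_i$ and numbers $\beta_i>0$ with
\begin{equation}\label{cub}
\sum_ic_n\beta_i\psi(z_i)=\int_M(\Lambda-Q)\psi\,dvol
\qquad(\psi\in\KK).
\end{equation}

We use normal coordinates $x$ near each $z_i$. Let $\omega_1$ be smooth
on $M'=M\setminus\{z_i\}$ and equal to $\beta_i\log\rho-\rho^{1/2}$
near $z_i$. As distributions,
\[
Q+\PP\omega_1=F_1-\sum_ic_n\beta_i\delta_{z_i},
\]
where $F_1=c\rho^{1/2-n}+O(\rho^{1-n})$ near $z_i$. In particular,
$F_1$ is integrable, and it is positive near the $z_i$. By \eqref{cub},
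$F_1-\Lambda$ is orthogonal to $\KK$.

Patch $F_1$, on very small balls around the $z_i$, to the constant
$\Lambda$. This gives a positive function which is arbitrarily close to
$\Lambda$ in $L^1$. We correct its moments against $\KK$ by a small
element of a fixed finite-dimensional subspace of $C_c^\infty(M')$
which is dual to $\KK$. The result is a positive function $F$ which
equals $F_1$ near the $z_i$, such that $F-F_1$ is orthogonal to $\KK$.
Hence $\PP\omega_2=F-F_1$ has a smooth solution on $M$.

By a cut-off at a small radius, we make $\omega_2$ constant near each
$z_i$. This changes $\PP\omega_2$ by $O(\rho^{1-n})$, which is dominated
by $F$. We obtain $\omega_0\in C^\infty(M')$ such that
$Q+\PP\omega_0$ has a positive lower bound on $M'$ and
\[
\omega_0=\beta_i\log\rho-\rho^{1/2}+\text{const}\quad\text{near }z_i .
\]

It remains to fill in the points. Near $z_i$, let $(g_*,\omega_*)$ be
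given by Theorem \ref{bubble} for $\beta=\beta_i$, with the standard
form valid for $\rho\ge R$. Let $\chi$ be a cut-off function in the
chart, and let $\vartheta\in C_c^\infty(\{\rho<R\})$. Both are equal to
$1$ near the origin. For small $\delta$, put
\begin{align*}
(g_\delta)_{jk}(x)&=g_{jk}(x)+(g_*-|dx|^2)_{jk}(x/\delta),\\
\omega_\delta&=\omega_0
+\chi\cdot\big(\omega_*(x/\delta)-\beta_i\log(\rho/\delta)\big)
+\vartheta(x/\delta)\rho^{1/2}.
\end{align*}
Both are smooth on $M$. For $\rho\ge R\delta$, we have $g_\delta=g$ and
$\omega_\delta=\omega_0-\delta^{1/2}\chi\rho^{-1/2}$. By \eqref{half},
$\PP(g)(-\chi\rho^{-1/2})$ is bounded from below. Hence
$Q(g_\delta)+\PP(g_\delta)\omega_\delta>0$ in this region for small
$\delta$. On $\rho\le R\delta$, we dilate the coordinates by
$\delta^{-1}$. Then $\delta^{-2}g_\delta\to g_*$ and, up to additive
constants, $\omega_\delta\to\omega_*$ in $C^\infty$. So the inequality
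holds there as well. By \eqref{law2}, the metric
$e^{2\omega_\delta}g_\delta$ has positive $Q$-curvature.
\end{proof}

\section{Lowering the $Q$-curvature}\label{low}

This section contains the proof of Theorem \ref{lower}. We allow all
$n\ge3$ and $2\le2N\le n$. Fix $p>n$ and the conjugate exponent $p'$.
Sobolev spaces refer to the given metric $g$, and $W^{-N,p}$ is the
dual of $W^{N,p'}$. Since $p>n$, the space $W^{N,p}$ embeds in
$C^{N-1}$, and its elements act boundedly by multiplication on
$W^{N,p'}$ and $W^{-N,p}$. We put $\PP^0=\PP-\lambda Q$. This operator
is formally self-adjoint and annihilates constants.

Choose a finite open cover $\{O_i\}$ of $M$ and functions
$\chi_i\in C_c^\infty(O_i)$ with $\sum\chi_i^2=1$. We may assume that
$O_i$ carries a function $\xi_i$ without critical points and
orthonormal one-forms $\theta_{i1},\theta_{i2}$ orthogonal to $d\xi_i$.
After multiplying the $\xi_i$ by suitable constants, we have
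$|d\xi_i|\ne|d\xi_j|$ on the common support of $\chi_i$ and $\chi_j$
for $i\ne j$. For a smooth function $V>0$, we define
\[
g_{\eps,V}=g+2\eps^N\sum_i
\frac{\chi_i\sqrt V}{\sqrt\kappa\,|d\xi_i|^N}\,
\sin(\xi_i/\eps)\,(\theta_{i1}^2-\theta_{i2}^2),
\]
with $\kappa$ as in Corollary \ref{signs}. The derivatives of order $j$
of $g_{\eps,V}-g$ are $O(\eps^{N-j})$.

\begin{lemm}\label{waves}
As $\eps\to0$,
\begin{align}
Q(g_{\eps,V})&\to Q(g)-V&&\text{in }W^{-N,p},\label{limQ}\\
\PP^0(g_{\eps,V})&\to\PP^0(g)&&\text{in the norm of }
\mathcal L(W^{N,p},W^{-N,p}).\label{limP}
\end{align}
The convergence is uniform for $V$ in a compact set of positive smooth
functions.
\end{lemm}

\begin{proof}
If $b$ is smooth and $d\Theta\ne0$ on its support, then $N$
integrations by parts give
\begin{equation}\label{osc}
\|b\,e^{\sqrt{-1}\,\Theta/\eps}\|_{W^{-N,p}}=O(\eps^N).
\end{equation}
We expand \eqref{mono} in powers of $g_{\eps,V}-g$. The remainder after
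the quadratic terms is uniformly $O(\eps^N)$.

The linear terms are oscillating functions with phases $\pm\xi_i$,
multiplied by powers $\eps^j$ with $j\ge-N$. The power $\eps^{-N}$
arises only if all $2N$ derivatives fall on the phase. Its coefficient
can therefore be computed for the flat metric with frozen coefficients,
and it vanishes by Theorem \ref{second}. By \eqref{osc}, the linear
terms are $O(\eps)$ in $W^{-N,p}$.

Up to $O(\eps)$, the quadratic terms can also be computed with frozen
coefficients. They have phases $\pm\xi_i\pm\xi_j$. By the choice of the
$\xi_i$ and by \eqref{osc}, only those with phase $\xi_i-\xi_i=0$
survive. For $\varphi=\sin\langle\xi,x\rangle$, the metrics
$g_{t\varphi}$ and $g_0+2t\varphi(dy_1^2-dy_2^2)$ differ by $t^2$ times
a periodic tensor, up to $O(t^3)$. The linearization of $Q$ at the flat
metric maps periodic tensors to functions with mean value zero. So
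Corollary \ref{signs}(i) applies, and the surviving terms add up to
$-\sum\chi_i^2V=-V$. This proves \eqref{limQ}.

For \eqref{limP}, let $h$ be any metric, and let $w$ and $\psi$ be
supported in a chart. Then
\[
2\int\psi\,\PP^0(h)w\,dvol(h)
=\int\big(\psi\PP^0(h)w+w\PP^0(h)\psi-\PP^0(h)(\psi w)\big)\,dvol(h).
\]
By the Leibniz rule, the right-hand side is a sum of integrals of
monomials
\[
A(h)\,\partial^{\alpha_1}h\cdots\partial^{\alpha_k}h\;
\partial^\beta w\;\partial^\gamma\psi,\qquad |\beta|,|\gamma|\ge1,
\]
with $2N$ derivatives in total. Call a factor excessive if
$|\alpha_i|\ge N$, $|\beta|>N$ or $|\gamma|>N$, respectively. A
monomial has at most one excessive factor. Since
$|\beta|,|\gamma|\ge1$, moving one derivative off that factor by
integration by parts makes no other factor excessive. By repetition, we
remove all excessive factors. Thus the bilinear form on
$W^{N,p}\times W^{N,p'}$ depends continuously on $h\in C^{N-1}$.

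Now $g_{\eps,V}\to g$ in $C^{N-1}$. Moreover, the perturbation is
trace-free, so the ratio of the volume forms tends to $1$ in $C^N$. A
partition of unity gives \eqref{limP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
For a small function $w$, put $e(w)=(1+\lambda w)^{1/\lambda}$ if
$\lambda>0$, and $e(w)=\exp w$ if $\lambda=0$. By \eqref{law1} and
\eqref{law2}, the metric $e(w)^2h$ has $Q$-curvature $f$ if and only if
\begin{equation}\label{eqn}
\PP^0(h)w+(1+\lambda w)Q(h)-f\,e(w)^{\lambda+2N}=0 .
\end{equation}
The operator $L=\PP^0(g)-2Nf$ is elliptic and formally self-adjoint.
Let $\KK$ be its kernel, and $\Pi$ the orthogonal projection onto
$\KK$. For $k$ in a small closed ball $D\subset\KK$ around $0$, the
function $V_k=Q(g)-f-k$ is positive. Let
$\Psi_{\eps,k}(w)\in W^{-N,p}$ be the left-hand side of \eqref{eqn} for
$h=g_{\eps,V_k}$. By Lemma \ref{waves}, these maps converge as
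$\eps\to0$ to
\[
\Psi_{0,k}(w)=\PP^0(g)w+(1+\lambda w)(f+k)-f\,e(w)^{\lambda+2N}.
\]
The convergence is in $C^1$ on a neighbourhood of $0\in W^{N,p}$, and
it is uniform in $k\in D$. We have
\[
\Psi_{0,k}(0)=k,\qquad \Psi_{0,k}'(0)=L+\lambda k .
\]

The operator $L$ maps $W^{N,p}\cap\ker\Pi$ isomorphically onto
$W^{-N,p}\cap\ker\Pi$. If $D$ and $\eps$ are small, the contraction
principle therefore gives a solution $w_{\eps,k}\in\ker\Pi$ of
\[
(1-\Pi)\Psi_{\eps,k}(w_{\eps,k})=0 .
\]
It is continuous in $k$, and it tends to $0$ in $W^{N,p}$ as
$\eps\to0$, uniformly on $D$. Hence the continuous maps
$k\mapsto\Pi\Psi_{\eps,k}(w_{\eps,k})$ converge uniformly to the
identity of $D$. By Brouwer's theorem, they have a zero $k(\eps)\in D$
for small $\eps$.

Now $w=w_{\eps,k(\eps)}$ solves \eqref{eqn} for the smooth metric
$h=g_{\eps,V_{k(\eps)}}$. By elliptic regularity, $w$ is smooth. The
metrics $e(w)^2h$ have $Q$-curvature $f$ and converge to $g$ in
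$C^{N-1}$. This proves Theorem \ref{lower}, and with it Theorem
\ref{main}.
\end{proof}

\end{document}
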